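# Gradings on blocks with abelian defect groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rouquier observed that Broué's conjecture predicts nontrivial gradings on all blocks of finite groups with nontrivial abelian defect groups. We prove that such gradings exist, and that the maximal tori of the outer automorphism group have the predicted dimension. The main tool is a Brauer construction for infinitesimal automorphisms. The proof does not use the classification of finite simple groups.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $p>0$ and $G$ a finite group. Let $B=kGb$ be a block with abelian defect group $D\ne1$. Its inertial quotient $E$ is a $p'$-subgroup of $\operatorname{Aut}(D)$.

A $\mathbb Z$-grading on $B$ is a cocharacter of the algebraic group $\operatorname{Aut}(B)$. Two gradings are graded Morita equivalent exactly when their cocharacters are conjugate in $\operatorname{Out}(B)$ ([Ro, §5]; see [Bog, §11]). A grading is *trivial* if its cocharacter in $\operatorname{Out}(B)$ is trivial. Thus gradings are governed by the maximal tori of the identity component $\operatorname{Out}^0(B)$.

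### Previous results

Rouquier [Ro] proved that $\operatorname{Out}^0(B)$ is invariant under stable equivalences of Morita type. The Brauer correspondent of $B$ is Morita equivalent to a twisted group algebra of $D\rtimes E$, which is graded. Hence Broué's conjecture predicts a nontrivial grading on $B$.

This argument applies whenever a stable equivalence with the Brauer correspondent is known, for example when $E$ acts freely on $D\setminus\{1\}$ (Puig; see [Li, Theorem 10.5.1]). For cyclic $D$, Bogdanic [Bog] computed the grading and proved it unique up to graded Morita equivalence and rescaling. Some families have direct constructions, notably the symmetric groups [BK]. To my knowledge, existence was open in general, even for principal blocks with elementary abelian defect groups.

The infinitesimal problem concerns $HH^1(B)$. Antrobus, Briggs and Rubio y Degrassi [ABR] proved that it is nonzero when $D$ is an abelian Sylow subgroup; see [An] for further work on nonvanishing. Linckelmann and Wang [LW1, LW2] obtained criteria for this Lie algebra to be solvable or simple, assuming normal defect or a stable equivalence with the Brauer correspondent.

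### New results

Write $D=\prod_nD_{(n)}$, with $D_{(n)}$ an $E$-stable product of cyclic groups of order $p^n$. Put
$$V_n=k\otimes_{\mathbb F_p}D_{(n)}/\Phi(D_{(n)}),\qquad V=\bigoplus_nV_n,\qquad \mathfrak l=\prod_n\operatorname{End}_{kE}(V_n)\cong\prod_i\mathfrak{gl}_{m_i}.$$
Then $r=\sum_im_i\geq 1$ is the number of composition factors of the $kE$-module $V=k\otimes D/\Phi(D)$.

**Theorem A.** *Let $B$ be any block with abelian defect group $D\neq1$.*

1. *The maximal tori of $\operatorname{Out}^0(B)$ have dimension $r$. In particular, $B$ has a nontrivial grading.*
2. *$B$ has a grading and a symmetrising form that vanishes outside a single degree $d$, where $d>0$ and $p\nmid d$.*
3. *If $p$ is odd, the reductive quotient of $\operatorname{Out}^0(B)$ has the root system of $\prod_iGL_{m_i}$.*

The Brauer correspondent has the same $D$ and $E$, so (1) and (3) are the answers predicted by Broué's conjecture.

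A derivation of an algebra $A$ is *integrable* if it is the coefficient of $t$ in a $k[[t]]$-automorphism of $A[[t]]$ that is the identity modulo $t$. This depends only on its class in $HH^1(A)$. We deduce Theorem A from the following local–global theorem.

**Theorem B.** *There is a surjective homomorphism of restricted Lie algebras*
$$\beta:HH^1(B)\longrightarrow\operatorname{Der}(kD)^E$$
*whose kernel consists of $p$-nilpotent elements. A class $x$ is integrable if and only if $\beta(x)$ is an integrable derivation of $kD$.*

**Corollary C.**

1. *$B$ has a unique nontrivial grading up to graded Morita equivalence and rescaling if and only if $V$ is simple. Otherwise it has infinitely many.*
2. *If $D$ is homocyclic, the automorphism group scheme of $B$ is smooth if and only if $C_D(E)=1$.*
3. *The Lie algebra $HH^1(B)$ is solvable if and only if $\operatorname{Der}(kD)^E$ is. It is simple if and only if $B$ is nilpotent and $D$ is elementary abelian of order at least $3$.*

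Part (1) determines how far Bogdanic's uniqueness theorem extends among blocks with abelian defect groups. Part (3) answers, for all these blocks, the question of Linckelmann and Rubio y Degrassi [LR] on simplicity of $HH^1(B)$. The normal defect case is in [LW2].

We do not prove that the gradings can be chosen non-negative, and we do not treat Theorem A(3) for $p=2$.

The idea of the proof is to transport automorphisms of $B[t]/(t^N)$, with their obstructions to lifting, to $kD[t]/(t^N)$. We then show that no obstruction is lost in the process.

## 2. Preliminaries

### Infinitesimal automorphisms

The material in this subsection is standard; see [Ge, FGM, BR].

Let $A$ be a finite-dimensional algebra and $N\ge2$. Put $R=k[t]/(t^N)$ and $RA=R\otimes A$. Let $\mathcal G_N(A)$ be the group of $R$-algebra automorphisms $\tau=1+t\tau_1+\cdots$ of $RA$.

Choose a linear lift $\tilde\tau$ of $\tau$ modulo $t^{N+1}$. The equation
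$$\tilde\tau(a)\tilde\tau(a')-\tilde\tau(aa')=t^Nc(a,a')\qquad(a,a'\in A)$$
defines a Hochschild cocycle $c$. Its class $\operatorname{ob}(\tau)\in HH^2(A)$ vanishes exactly when $\tau$ lifts to $\mathcal G_{N+1}(A)$. For a subalgebra $\Lambda$, its restriction to $HH^2(\Lambda,A)$ vanishes exactly when $\tau|_\Lambda$ lifts to a homomorphism $\Lambda\to A[t]/(t^{N+1})$. Composing lifts shows that $\operatorname{ob}$ is a group homomorphism.

By an *inner change* of $\tau$ we mean composition with conjugation by a unit in $1+tRA$. This does not affect $[\tau_1]\in HH^1(A)$, the class $\operatorname{ob}(\tau)$, or the action on the centre.

Define additive groups
$$I_N(A)=\{[\tau_1]\},\qquad O_N(A)=\{\operatorname{ob}(\tau)\},\qquad O'_N(A)=\{\operatorname{ob}(\tau):[\tau_1]=0\},$$
where $\tau$ runs over $\mathcal G_N(A)$. Put $O_1(A)=0$. The rule $[\tau_1]\mapsto\operatorname{ob}(\tau)$ gives an exact sequence
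$$0\to I_{N+1}(A)\to I_N(A)\to O_N(A)/O'_N(A)\to0.\tag{2.1}$$
The substitution $t\mapsto t^{N/m}$ shows that
$$O_m(A)\subseteq O'_N(A)\quad\text{if }m\mid N\text{ and }m<N.\tag{2.2}$$

The integrable classes are those in $\bigcap_NI_N(A)$. Indeed, the $\mathcal G_N(A)$ are algebraic groups over $k$. The images of $\mathcal G_M(A)$ in $\mathcal G_N(A)$ are closed, so they stabilise as $M$ grows, and the stable images lift to the inverse limit.

We give $\operatorname{Aut}(A)$ its reduced, hence smooth, structure. Every $k[[t]]$-point of the automorphism scheme factors through it. Its Lie algebra therefore consists of the integrable derivations, and the automorphism scheme is smooth exactly when all derivations are integrable. Since the inner automorphism group has dimension $\dim A-\dim Z(A)$,
$$\operatorname{Lie}\operatorname{Out}^0(A)=\{x\in HH^1(A):x\text{ is integrable}\}.\tag{2.3}$$

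### Facts about blocks

Fix a maximal $B$-Brauer pair $(D,e_D)$, so that $E=N_G(D,e_D)/C_G(D)$. For $Q\le D$, let $(Q,e_Q)\le(D,e_D)$ be the corresponding pair and put $B_Q=kC_G(Q)e_Q$. Set
$$\Omega=\{u\in D:u^p=1\},\qquad D'=[D,E],\qquad D_0=C_D(E).$$
We use the following results. See [Go, §5.2] for (F1) and [Li] for (F2)–(F4).

**(F1)** We have $D=D'\times D_0$, the group $E$ acts faithfully on $\Omega$, and a decomposition $D=\prod D_{(n)}$ as above exists.

**(F2)** Every $B$-Brauer pair is conjugate to some $(Q,e_Q)$. The block $B_Q$ has maximal Brauer pair $(D,e_D)$ and inertial quotient $C_E(Q)$. For $Q\le P\le D$ we have $e_P\operatorname{Br}_P(e_Q)=e_P$.

**(F3)** The block $B$ is nilpotent exactly when $E=1$, and it is then a matrix algebra over $kD$. In general $Z(B_D)=kDe_D\cong kD$, and $e_D=\operatorname{Tr}_D^{C_G(D)}(a_0)$ for a linear combination $a_0$ of $p'$-elements of $C_G(D)$.

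**(F4)** Let $i\in B^D$ be a source idempotent belonging to $(D,e_D)$, and let $A=iBi$. Identify $kD$ with $kDi\subseteq A$. Then $\operatorname{Br}_Q(i)\in B_Q$ for $Q\le D$. The bimodule $Bi$ gives a Morita equivalence between $B$ and $A$. The algebra $A$ is projective over $kD$ on both sides and is a bimodule summand of $A\otimes_{kD}A$. The natural map from $kD$ to the Brauer quotient $A(D)$ is an isomorphism.

**(F5)** (Puig's hyperfocal subalgebra theorem [Pu, Theorem 1.8].) There is a $D$-stable unital subalgebra $A'\subseteq A$ containing $D'$ such that $A=\bigoplus_{z\in D_0}A'z$.

Define an algebra homomorphism $\rho:Z(B)\to kD$ by $e_D\operatorname{Br}_D(z)=\rho(z)e_D$. The usual formula for the Brauer image of a relative trace gives
$$\rho\bigl(b\operatorname{Tr}_D^G(ya_0)\bigr)=\sum_{x\in E}x(y)\qquad(y\in kD).\tag{2.4}$$
Thus the image of $\rho$ is $(kD)^E$.

## 3. A Brauer construction for infinitesimal automorphisms

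In this section $G$ is any finite group. We identify $HH^n(kK,W)$ with $H^n(K,W)$ for the conjugation action of a group $K$.

Let $u\in G$ have order $p$ and put $C=C_G(u)$. Write $kG=kC\oplus M$, where $M$ is spanned by $G\setminus C$. This is a decomposition of $kC$-bimodules, and $M$ is a free $k\langle u\rangle$-module under conjugation. Let $\operatorname{pr}$ be the projection onto $kC$. Restriction to $C$ followed by $\operatorname{pr}$ defines
$$\operatorname{Br}_u:HH^n(kG)\to HH^n(kC).$$

**Lemma 3.1.** *Let $u\in K\le C$.*

1. *If $L\le K$ and $u\notin L$, then $\operatorname{Tr}_L^K:H^n(L,kC)\to H^n(K,kC)$ is zero.*
2. *For $a\in(kG)^K$ and $x\in H^n(K,kG)$, we have $\operatorname{pr}(ax)=\operatorname{pr}(a)\operatorname{pr}(x)$ and $\operatorname{pr}(xa)=\operatorname{pr}(x)\operatorname{pr}(a)$.*

*Proof.* (1) Restriction from $L\times\langle u\rangle$ to $L$ is surjective, since $u$ acts trivially on $kC$. Restriction followed by transfer is multiplication by $p$. So the transfer to $L\times\langle u\rangle$ is already zero.

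(2) The element $a-\operatorname{pr}(a)$ is a combination of orbit sums $\operatorname{Tr}_L^K(g)$ with $u\notin L$. By (1),
$$\operatorname{pr}\bigl(\operatorname{Tr}_L^K(g)x\bigr)=\operatorname{Tr}_L^K\bigl(\operatorname{pr}(g\operatorname{res}_Lx)\bigr)=0.$$
The argument on the other side is the same. ∎

A similar vanishing of transfers is used in the derived Satake isomorphism of [Ve].

**Proposition 3.2.** *For every $\tau\in\mathcal G_N(kG)$ there is $\sigma\in\mathcal G_N(kC)$ with*
$$[\sigma_1]=\operatorname{Br}_u[\tau_1],\qquad\operatorname{ob}(\sigma)=\operatorname{Br}_u\operatorname{ob}(\tau),\qquad\sigma(\operatorname{Br}_uz)=\operatorname{Br}_u(\tau z)\quad(z\in Z(kG)).$$

*Proof.* Put $v=\tau(u)$.

*Step 1: after an inner change, $v\in RC$.* Suppose that the $M$-component of $v$ is $t^jm$ modulo $t^{j+1}$, where $1\le j<N$. The $M$-component of the equation $v^p=1$ gives
$$\sum_{l=0}^{p-1}u^lmu^{p-1-l}=0.$$
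Thus $mu^{-1}$ has trace zero in the free $k\langle u\rangle$-module $M$. It follows that $m=ua-au$ for some $a\in M$. Conjugation by $1+t^ja$ removes the term $t^jm$. Repeat for increasing $j$.

*Step 2: $v$ is central in $RC$.* Conjugation by $v$ preserves $RC$ and $RM$. By Nakayama's lemma and a dimension count, $RM$ is free over the group ring $R\langle v\rangle$. Hence
$$\mathcal I:=(RM)^v=\operatorname{Tr}_1^{\langle v\rangle}(RM)$$
is an $R$-direct summand of $RM$, free of rank $(\dim M)/p$. Now $\tau$ maps $(RG)^u=RC\oplus(RM)^u$ isomorphically onto $(RG)^v=(RC)^v\oplus\mathcal I$. Comparing dimensions gives $(RC)^v=RC$.

Consequently $\mathcal I=\operatorname{Tr}_1^{\langle v\rangle}(RG)$ is an ideal of $(RG)^v$, and $\operatorname{pr}:(RG)^v\to RC$ is an algebra homomorphism. Define
$$\sigma=\operatorname{pr}\circ\,\tau|_{RC}\in\mathcal G_N(kC).$$
The first identity is immediate. The third holds because $\tau$ maps $\operatorname{Tr}_1^{\langle u\rangle}(RG)$ onto $\mathcal I$.

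*Step 3: the obstruction.* Choose a linear lift $\tilde\tau$ modulo $t^{N+1}$. For $x\in kC$, write $\tilde\tau(x)=\tilde\sigma(x)+\mu(x)$ according to the decomposition $kC\oplus M$. For $x,y\in kC$,
$$\operatorname{pr}\bigl(\tilde\tau(x)\tilde\tau(y)-\tilde\tau(xy)\bigr)=\tilde\sigma(x)\tilde\sigma(y)-\tilde\sigma(xy)+\operatorname{pr}\bigl(\mu(x)\mu(y)\bigr).$$
Modulo $t^N$, the elements $\mu(x)$ and $\mu(y)$ lie in $\mathcal I\cap tRM=t\mathcal I$. Therefore $\mu(x)\mu(y)=t^2mm'$ modulo $t^{N+1}$, where $m,m'$ lift elements of $\mathcal I$. As $\mathcal I^2\subseteq\mathcal I\subseteq RM$, the element $\operatorname{pr}(mm')$ is divisible by $t^N$. So the last term of the display vanishes, which proves the second identity. ∎

We do not claim that $\tau\mapsto\sigma$ is a group homomorphism. The following first-order statement is enough.

**Proposition 3.3.** *The map $\operatorname{Br}_u:HH^1(kG)\to HH^1(kC)$ is a homomorphism of restricted Lie algebras.*

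*Proof.* By Steps 1 and 2 with $N=2$, every class has a representative $\delta$ with $\delta(u)=uz_\delta$ and $z_\delta\in Z(kC)$. We use only such representatives. Put
$$\bar\delta=\operatorname{pr}\circ\,\delta|_{kC},\qquad\Theta_j(a)=\sum_{l=0}^{p-1}l^ju^lau^{-l},$$
with $0^0=1$. For $x\in kC$, the element $\delta(x)$ commutes with $u$. Hence $\delta(x)-\bar\delta(x)\in\Theta_0(kG)$.

The Leibniz rule gives
$$\delta\Theta_j(a)=\Theta_j(\delta a)+\Theta_{j+1}([z_\delta,a]).$$
Moreover $\operatorname{pr}\Theta_j(a)=(\sum_ll^j)\operatorname{pr}(a)$. This vanishes if $j\le p-2$, and it vanishes for every $j$ if $a$ has the form $[z_\delta,a']$. Thus $\operatorname{pr}\,\delta_1\cdots\delta_n$ kills $\Theta_0(kG)$ for $0\le n\le p-1$. By induction,
$$\operatorname{pr}\,\delta_1\cdots\delta_n|_{kC}=\bar\delta_1\cdots\bar\delta_n\qquad(n\le p).$$
The cases $n=2$ and $n=p$ give the result. ∎

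## 4. The map β

We return to the block $B$. For $U\le\Omega$, restriction and projection define $\operatorname{Br}_U:HH^n(kG)\to HH^n(kC_G(U))$. This is a composite of maps from §3. By Lemma 3.1(2) and (F2), the maps
$$e_U\operatorname{Br}_U:HH^n(B)\to HH^n(B_U)$$
are transitive along chains of subgroups of $\Omega$.

By (F1) and (F2), the block $B_\Omega$ has trivial inertial quotient. By (F3) and (2.4), its map $\rho$ is an isomorphism $Z(B_\Omega)\cong kD$. Using it, write $B_\Omega=S\otimes kD$ with $S$ a matrix algebra. Define
$$\beta:HH^n(B)\xrightarrow{\ e_\Omega\operatorname{Br}_\Omega\ }HH^n(B_\Omega)\cong HH^n(kD).$$
For $U\le\Omega$, the map $\beta$ for $B$ is the composite of $e_U\operatorname{Br}_U$ with the map $\beta$ for $B_U$.

**Proposition 4.1.**

1. *The image of $\beta$ is $HH^n(kD)^E$. In degree one, $\beta$ is a homomorphism of restricted Lie algebras.*
2. *For every $\tau\in\mathcal G_N(B)$ there is $\sigma\in\mathcal G_N(kD)$ with $\sigma_1=\beta[\tau_1]$, $\operatorname{ob}(\sigma)=\beta\operatorname{ob}(\tau)$, and $\sigma\rho=\rho\tau$ on $Z(B)$.*

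*Proof.* (1) The last assertion follows from Proposition 3.3.

The group $N_G(D,e_D)$ acts trivially on $HH^n(B)$. By the Skolem–Noether theorem, it acts on $S\otimes kD$ through its natural action on $kD$, up to inner automorphisms. So the image of $\beta$ consists of $E$-fixed elements.

Conversely, put $H=C_G(\Omega)$ and let $y\in HH^n(B_\Omega)$ be $E$-fixed. Since $e_\Omega$ is a relative trace from $D$, we have $y=\operatorname{Tr}_D^H(y_0)$ for some $y_0\in H^n(D,kH)$. Put $x=\operatorname{Tr}_D^G(y_0)\in H^n(G,kG)$.

The Mackey formula expresses $\operatorname{Br}_\Omega(x)$ as a sum of transfers to $H$ from subgroups $H\cap{}^gD$, with coefficients in $kH$. By Lemma 3.1(1), such a term vanishes unless $\Omega\le{}^gD$, that is, unless $g\in N_G(\Omega)$. Hence
$$\operatorname{Br}_\Omega(x)=\sum_{g\in N_G(\Omega)/H}{}^gy.$$
The Frattini argument and (F1) give $N_G(\Omega,e_\Omega)/H\cong E$. Multiplying by $e_\Omega$, we obtain $\beta(bx)=|E|y$.

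(2) Extend $\tau$ by the identity on the other blocks of $kG$. Apply Proposition 3.2 along a composition series of $\Omega$. Infinitesimal automorphisms fix central idempotents, so we obtain an element of $\mathcal G_N(S\otimes kD)$. As $S$ is separable, an inner change makes it the identity on $S$. It then has the form $1\otimes\sigma$, and $\sigma$ has the required properties. ∎

## 5. Powers of central elements

Let $s$ be a symmetrising form on a finite-dimensional algebra. The *divergence* of a derivation $\delta$ is the central element defined by
$$s(\delta a)=s(\operatorname{div}(\delta)\,a)\quad\text{for all }a.$$
It depends only on the class of $\delta$. For central $z$, the Leibniz rule gives
$$\operatorname{div}(z\delta)=z\operatorname{div}(\delta)-\delta(z).\tag{5.1}$$
On group algebras we take $s$ to be the coefficient of $1$.

We recall a formula from [BKL], also used in [ABR]. Let $g\in G$, let $\psi\in\operatorname{Hom}(C_G(g),k)$, and let $\delta$ represent $\operatorname{Tr}_{C_G(g)}^G(g\otimes\psi)\in H^1(G,kG)$. Then
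$$\operatorname{div}(\delta)=-\psi(g)\operatorname{Tr}_{C_G(g)}^G(g).\tag{5.2}$$
To check this, take $\delta(h)=f(h)h$, where the cocycle $f$ has values in the span of the conjugates of $g$. The coefficient of $h$ in $\operatorname{div}(\delta)$ is its coefficient in $f(h^{-1})$. This is zero unless $h$ is conjugate to $g$. For $h=g$ it is $\psi(g^{-1})$, by Shapiro's lemma.

**Proposition 5.1.** *If $z\in Z(B)$ and $\rho(z^p)=0$, then $z^p=0$.*

*Proof.* Suppose $y=z^p\neq0$. Choose $Q\le D$ of maximal order with $e_Q\operatorname{Br}_Q(y)\ne0$. By hypothesis, $Q<D$. Replacing $(G,B,z)$ by $(C_G(Q),B_Q,e_Q\operatorname{Br}_Qz)$, we may assume that $Q$ is central in $G$.

By maximality and the conjugacy statement in (F2), $\operatorname{Br}_P(y)=0$ whenever $Q<P\le D$. Thus every element in the support of $y$ has centraliser $Q$ in $D$. It follows that $y=\operatorname{Tr}_Q^D(y')$ for some $y'\in kG$.

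Choose $\chi\in\operatorname{Hom}(D,k)$ and $w\in D$ with $\chi(Q)=0$ and $\chi(w)=1$. By (2.4), the element $b\operatorname{Tr}_D^G(wa_0)$ is a unit of the local algebra $Z(B)$. Hence there is a $p'$-element $h\in C_G(D)$ such that, for $g=wh$, the element $b\operatorname{Tr}_D^G(g)$ is a unit.

Let $\delta$ represent $\operatorname{Tr}_D^G(g\otimes\chi)$, and put $\psi=\operatorname{Tr}_D^{C_G(g)}\chi$. Since $w$ is central in $C_G(g)$,
$$\psi(g)=\psi(w)=|C_G(g):D|.$$
So (5.2) gives $\operatorname{div}(\delta)=-\operatorname{Tr}_D^G(g)$.

On the other hand, the projection formula gives
$$[y\delta]=\operatorname{Tr}_Q^G(y'g\otimes\chi|_Q)=0.$$
Also $\delta(y)=pz^{p-1}\delta(z)=0$. By (5.1), $y\operatorname{Tr}_D^G(g)=0$. Hence $y=0$, a contradiction. ∎

## 6. Obstructions are detected on the defect group

Let $A=iBi$ and $A'$ be as in (F4) and (F5). We identify $HH^*(B)$ with $HH^*(A)$ through the functor $W\mapsto iWi$ on bimodules. In particular, we identify $Z(B)$ with $Z(A)$.

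The tensor decomposition below is a form of the splitting theorems of Koshitani–Külshammer [KK] and Watanabe [Wa]. We include a proof.

**Lemma 6.1.** *Write $D_0=\prod_j\langle z_j\rangle$, with $z_j$ of order $n_j>1$. There are $y_j\in Z(A)$ such that*
$$A=A'\otimes\Gamma,\qquad\Gamma=k[y_1,y_2,\dots]/(y_j^{n_j}),$$
*and the following hold.*

1. *We have $\ker\rho=I'\Gamma$, where $I'=A'\cap\ker\rho$ is nilpotent.*
2. *For $\Lambda=kD'\otimes\Gamma$, restriction $HH^n(A)\to HH^n(\Lambda,A)$ is injective for all $n$.*

*Proof.* By (F5), $A$ is graded by the abelian group $D_0$, with $D$-stable components $A'z$. Both $Z(A)$ and $A(D)=kD$ inherit this grading, and $\rho:Z(A)\to A(D)$ preserves it.

By (2.4), each $z_j$ has a preimage $\gamma_j\in Z(A)$, which we may take homogeneous of degree $z_j$. Put $y_j=\gamma_j-1$. Then $\rho(y_j^{n_j})=0$, so Proposition 5.1 gives $y_j^{n_j}=0$. Thus $z_j\mapsto\gamma_j$ defines a homomorphism $z\mapsto\gamma_z$ from $D_0$ to $Z(A)^\times$, and $A'z=A'\gamma_z$. This proves the decomposition. Part (1) follows because $\ker\rho$ is a proper graded ideal of the local algebra $Z(A)$.

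For (2), put $W=A'\otimes_{kD'}A'$. As $A'$-bimodules,
$$A\otimes_{kD}A\cong A'\otimes_{kD'}kD\otimes_{kD'}A'\cong W^{\oplus|D_0|}.$$
By (F4), $A'$ is a summand of this bimodule. Every bimodule map $W\to A'$ has the form $a\otimes a'\mapsto aca'$ with $c\in(A')^{D'}$, so it factors through the multiplication map $W\to A'$. Therefore multiplication splits.

Tensoring with $\Gamma$ shows that $A\otimes_\Lambda A\to A$ splits. The algebra $A$ is projective over $\Lambda$ on both sides, since $A'$ is so over $kD'$. Restriction is therefore the injective map
$$\operatorname{Ext}^n_{A^e}(A,A)\to\operatorname{Ext}^n_{A^e}(A\otimes_\Lambda A,A)\cong HH^n(\Lambda,A).\qquad∎$$

We write $e_u$ and $B_u$ for $e_{\langle u\rangle}$ and $B_{\langle u\rangle}$.

**Lemma 6.2.** *Let $n>0$ and $x\in HH^n(B)$. If $e_u\operatorname{Br}_u(x)=0$ for every $u\in D'$ of order $p$, then $x$ restricts to zero in $HH^n(kD',A)$.*

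*Proof.* The maps $w\mapsto iwi$ form a natural transformation $W\to iWi$ of $kD'$-bimodules. Hence the class in question is
$$y=i\cdot\operatorname{res}_{D'}(x)\cdot i\in H^n(D',A)\subseteq H^n(D',kG).$$
For $u\in D'$ of order $p$, Lemma 3.1(2) shows that its projection to $H^n(D',kC_G(u))$ is
$$\operatorname{Br}_u(i)\cdot\operatorname{res}_{D'}\operatorname{Br}_u(x)\cdot\operatorname{Br}_u(i).$$
This is zero, because $\operatorname{Br}_u(i)\in B_u$.

Decompose $kG$ according to the conjugation orbits of $D'$ on $G$. Free orbits have no cohomology in positive degree. Every other orbit lies in some such $C_G(u)$, since $D'$ is abelian. Hence $y=0$. ∎

For $1\ne u\in D'$, the inertial quotient $C_E(u)$ of $B_u$ is smaller than $E$, by (F1). We prove the next two propositions by induction on $|E|$. When $E=1$ we have $D'=1$, and the induction hypothesis is not used.

**Proposition 6.3.** *If $\tau\in\mathcal G_N(B)$ and $\beta\operatorname{ob}(\tau)=0$, then $\operatorname{ob}(\tau)=0$.*

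*Proof.* After an inner change, $\tau$ fixes $i$ and so restricts to $RA$. We lift its restrictions to $kD'$ and to $\Gamma$ separately.

Let $u\in D'$ have order $p$. By Proposition 3.2, the class $e_u\operatorname{Br}_u\operatorname{ob}(\tau)$ is the obstruction of an element of $\mathcal G_N(B_u)$. It is killed by the map $\beta$ for $B_u$, so it vanishes by induction. By Lemma 6.2, $\tau|_{kD'}$ lifts to a homomorphism $kD'\to A[t]/(t^{N+1})$.

Next, $\tau(y_j)$ is central. Represent it by a polynomial
$$Y_j=\sum_{l<N}y_{jl}t^l\in Z(A)[t].$$
Let $\sigma$ be given by Proposition 4.1(2). Since $\operatorname{ob}(\sigma)=0$, it lifts to some $\tilde\sigma\in\mathcal G_{N+1}(kD)$. We have $\rho(Y_j)\equiv\tilde\sigma(\rho y_j)$ modulo $t^N$, and therefore
$$\sum_l\rho(y_{jl}^{n_j})\,t^{ln_j}=\rho(Y_j)^{n_j}\equiv\tilde\sigma(\rho y_j)^{n_j}=0\pmod{t^{N+1}}.$$
By Proposition 5.1, $y_{jl}^{n_j}=0$ whenever $ln_j\le N$. Thus $Y_j^{n_j}\equiv0$ modulo $t^{N+1}$. So $y_j\mapsto Y_j$ lifts $\tau|_\Gamma$ to a homomorphism with central image.

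The two lifts commute, so together they lift $\tau|_\Lambda$. Hence $\operatorname{ob}(\tau)$ restricts to zero on $\Lambda$, and it vanishes by Lemma 6.1(2). ∎

**Proposition 6.4.** *Every $x\in HH^1(B)$ with $\beta(x)=0$ is $p$-nilpotent.*

*Proof.* By induction, $e_u\operatorname{Br}_u(x)$ is $p$-nilpotent for each $u\in D'$ of order $p$. By Proposition 3.3, we may replace $x$ by an iterated $p$-th power and assume that all these classes vanish. By Lemma 6.2, $x$ is then represented by a derivation $\delta$ of $A$ that is zero on $kD'$.

Proposition 4.1(2) with $N=2$ gives $\rho(\delta y_j)=\beta(x)(\rho y_j)=0$. Thus $\delta(y_j)\in I'\Gamma$. Consider the $A'$-linear derivation
$$\delta'=\sum_j\delta(y_j)\,\frac{\partial}{\partial y_j}$$
of $A'\otimes\Gamma$. It agrees with $\delta$ on $\Lambda$, so it also represents $x$, by Lemma 6.1(2). It maps $(I')^mA$ into $(I')^{m+1}A$ for all $m\geq0$, so it is nilpotent. ∎

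## 7. Proof of Theorem B

By Propositions 4.1 and 6.4, only the assertion about integrability remains.

We first compute the obstructions for $kD=k[x_1,x_2,\dots]/(x_j^{q_j})$, where the $q_j$ are the orders of the cyclic factors of $D$. An element $\sigma\in\mathcal G_N(kD)$ is given by polynomials
$$X_j=x_j+\sum_{1\le l<N}f_{jl}t^l\quad\text{with}\quad X_j^{q_j}=\sum_lf_{jl}^{q_j}t^{lq_j}\equiv0\pmod{t^N}.$$
In particular,
$$\eta\in\operatorname{Der}(kD)\text{ is integrable}\iff\eta(x_j)^{q_j}=0\text{ for all }j.\tag{7.1}$$
For sufficiency, use $x_j\mapsto x_j+t\eta(x_j)$.

Let $g_j$ be the coefficient of $t^N$ in $X_j^{q_j}$. It equals $f_{j,N/q_j}^{q_j}$ if $q_j\mid N$, and is zero otherwise. Take the linear lift $x^a\mapsto X^a$ on the monomial basis. Its obstruction cocycle sends $(x^a,x^{a'})$ to
$$g_j\,x_j^{a_j+a'_j-q_j}\prod_{l\ne j}x_l^{a_l+a_l'}$$
if $j$ is the only index with $a_j+a'_j\ge q_j$, and to zero if there is no such index or more than one. So $\operatorname{ob}(\sigma)$ depends only on the tuple $(g_j)$, and not on $N$.

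Let $q$ be the largest power of $p$ that is a proper divisor of $N$, allowing $q=1$. We claim that
$$O'_N(kD)\subseteq O_q(kD).\tag{7.2}$$
Indeed, if $\sigma_1=0$, then $g_j=0$ unless $q_j\mid q$. This settles the case $q=1$. For $q>1$, send $x_j$ to $x_j+t^{q/q_j}f_{j,N/q_j}$ when $q_j\mid q$, and fix the other generators. This defines an element of $\mathcal G_q(kD)$ with the same tuple $(g_j)$, which proves (7.2).

We now prove by induction on $N$ that
$$(\mathrm a_N)\quad I_N(B)=\beta^{-1}\bigl(I_N(kD)\bigr),\qquad\qquad(\mathrm b_N)\quad\beta\bigl(O_N(B)\bigr)=O_N(kD)^E.$$
Statements $(\mathrm a_2)$ and $(\mathrm b_1)$ are trivial. Assume $(\mathrm a_N)$, and $(\mathrm b_m)$ for all $m<N$.

By (7.2), $(\mathrm b_q)$, (2.2) and Proposition 4.1,
$$O'_N(kD)^E\subseteq O_q(kD)^E=\beta\bigl(O_q(B)\bigr)\subseteq\beta\bigl(O'_N(B)\bigr)\subseteq O'_N(kD)^E.$$
Thus
$$\beta\bigl(O'_N(B)\bigr)=O'_N(kD)^E.\tag{7.3}$$

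Proposition 4.1 gives a commutative square
$$\begin{array}{ccc}
I_N(B)&\longrightarrow&O_N(B)/O'_N(B)\\
\downarrow&&\downarrow\\
I_N(kD)^E&\longrightarrow&O_N(kD)^E/O'_N(kD)^E .
\end{array}$$
The left map is surjective by $(\mathrm a_N)$ and Proposition 4.1(1). The bottom map is surjective by (2.1), since taking $E$-fixed points is exact on $\mathbb F_pE$-modules. So the right map is surjective, and with (7.3) this gives $(\mathrm b_N)$.

The right map is also injective, by Proposition 6.3 and (7.3). Comparing the kernels of the horizontal maps gives $(\mathrm a_{N+1})$.

This completes the induction. Intersecting the equalities $(\mathrm a_N)$ over all $N$ proves Theorem B. ∎

## 8. Proof of Theorem A

Put $J=J(kD)$. Identify $V_n$ with an $E$-stable complement to $J(kD_{(n)})^2$ in $J(kD_{(n)})$. We may take the generators $x_j$ of §7 to be a union of bases of the $V_n$. Then $\operatorname{Der}(kD)=\operatorname{Hom}_k(V,kD)$. By (7.1), a derivation is integrable exactly when it maps each $V_n$ into
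$$K_n=\{f\in kD:f^{p^n}=0\}.$$
The monomial basis shows that $V_n\subseteq K_n\subseteq V_{\le n}+J^2$, where $V_{\le n}=\bigoplus_{m\le n}V_m$.

An integrable derivation therefore preserves $J$ and the flag $(V_{\le n})$ in $J/J^2$. Acting on the successive quotients defines a restricted Lie homomorphism
$$\lambda:\{\eta\in\operatorname{Der}(kD)^E:\eta\text{ integrable}\}\to\mathfrak l$$
(compare [LW1, Lemma 5.9]). It is surjective because $V_n\subseteq K_n$. Elements of its kernel act nilpotently on $J/J^2$, and hence on $kD$.

By Theorem B and (2.3),
$$\pi=\lambda\beta:\operatorname{Lie}\operatorname{Out}^0(B)\to\mathfrak l$$
is a surjective restricted homomorphism whose kernel consists of $p$-nilpotent elements.

**Proof of (1).** Let $T$ be a torus of $\operatorname{Out}^0(B)$. Its Lie algebra has a basis of commuting elements with $x^{[p]}=x$, and has no nonzero $p$-nilpotent element. So $\pi$ embeds it as a simultaneously diagonalisable subspace of $\mathfrak l$. Hence $\dim T\le r$.

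Conversely, let $\mathfrak d\subseteq\mathfrak l$ be the diagonal subalgebra. Choose $x\in\mathfrak d$ whose $r$ entries are linearly independent over $\mathbb F_p$, and lift it to $y\in\operatorname{Lie}\operatorname{Aut}^0(B)$. Replacing $x$ and $y$ by iterated $p$-th powers, we may assume that $y$ is semisimple.

Every semisimple element of the Lie algebra of a connected linear algebraic group is tangent to a torus [Bor, 11.8]. So $y\in\operatorname{Lie}\widetilde T$ for a torus $\widetilde T\subseteq\operatorname{Aut}^0(B)$. The iterated $p$-th powers of $x$ span $\mathfrak d$, by the Moore determinant. Thus the image of $\operatorname{Lie}\widetilde T$ in $\mathfrak l$ contains $\mathfrak d$, and the image of $\widetilde T$ in $\operatorname{Out}^0(B)$ has dimension at least $r$.

**Proof of (2).** For an integrable derivation $\delta$ of a block, let $\nu(\delta)\in k$ be the residue of $\operatorname{div}(\delta)$ modulo the radical of the centre. This does not depend on the symmetrising form. Indeed, replacing $s$ by $s(c\,\cdot)$, for a central unit $c$, subtracts $c^{-1}\delta(c)$ from the divergence, and an integrable derivation maps the centre into its radical.

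The definition of divergence gives $\operatorname{div}(\operatorname{Br}_\Omega\delta)=\operatorname{Br}_\Omega(\operatorname{div}\delta)$. Using a product form on $S\otimes kD$, we deduce that $\nu(\delta)=\nu(\beta[\delta])$. An integrable derivation $\eta$ of $kD$ multiplies the socle element $\prod_jx_j^{q_j-1}$ by $-\operatorname{tr}(\eta\mid J/J^2)$. Evaluating a symmetrising form on this element gives
$$\nu(\delta)=-\operatorname{tr}\bigl(\pi[\delta]\mid V\bigr).$$

The simple $kE$-modules have dimensions prime to $p$, so this trace is not identically zero on $\mathfrak d$. The space $\operatorname{Lie}\widetilde T$ is spanned by differentials of cocharacters. Hence some grading has an Euler derivation $\varepsilon$, acting as $j$ in degree $j$, with $\nu(\varepsilon)\ne0$.

For this grading, the space $Z(B)s$ of trace forms on $B$ is graded. The degenerate forms constitute the hyperplane $J(Z(B))s$. So some homogeneous component $s'$ of $s$ is a symmetrising form. If $s'$ is supported in degree $d$, then $s'\varepsilon=ds'$, and so $d=\nu(\varepsilon)\neq0$ in $k$. Negating the grading if necessary gives $d>0$.

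**Proof of (3).** By Engel's theorem and irreducibility of the natural modules, $\mathfrak l$ has no nonzero ideal consisting of nilpotent matrices. Thus $\pi$ factors through the Lie algebra $\mathfrak g$ of the reductive quotient. The kernel $\mathfrak n\subseteq\mathfrak g$ is the largest ideal consisting of $p$-nilpotent elements, so it is stable under a maximal torus $T$ of that quotient.

Since $\mathfrak n\cap\operatorname{Lie}T=0$, the ideal $\mathfrak n$ is a sum of root spaces. For odd $p$, each $[\mathfrak g_\alpha,\mathfrak g_{-\alpha}]$ is a nonzero subspace of $\operatorname{Lie}T$. Therefore $\mathfrak n=0$ and $\mathfrak g\cong\mathfrak l$. By (1) we may arrange that $\operatorname{Lie}T=\mathfrak d$.

As $p$ is odd, the off-diagonal matrix units $e_{ab}\in\mathfrak l$ have distinct nonzero $\mathfrak d$-weights. The lines they span are therefore the root spaces of $T$, say with roots $\alpha_{ab}$. The bracket relations give $\alpha_{ba}=-\alpha_{ab}$ and $\alpha_{ab}+\alpha_{bc}=\alpha_{ac}$ for distinct $a,b,c$. The roots $\alpha_{a,a+1}$, taken over all factors, are linearly independent because their differentials are. So the root system is the union of systems of type $A_{m_i-1}$. ∎

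## 9. Proof of Corollary C

(1) Every cocharacter of $\operatorname{Out}^0(B)$ is conjugate into a fixed maximal torus $T$, and has a positive multiple that lifts to a grading. Two cocharacters of $T$ are conjugate in $\operatorname{Out}(B)$ exactly when they are conjugate under the finite group $N(T)/C(T)$. So the classes in question are the orbits of a finite group on the lines in $\mathbb Q^r$. There is one orbit if $r=1$, and there are infinitely many if $r>1$.

(2) If $D$ is homocyclic of exponent $p^n$, then $K_n=J$. By Theorem B, all derivations of $B$ are integrable exactly when $\operatorname{Hom}_{kE}(V,kD/J)=0$. This is equivalent to $D_0=1$.

(3) The kernel of $\beta$ is nilpotent by Engel's theorem, which gives the solvability statement.

Suppose $HH^1(B)$ is simple. Then it is isomorphic to $\operatorname{Der}(kD)^E$. The algebra $kD'$ is generated by an $E$-submodule of its radical with no trivial constituent. Hence $E$-invariant derivations preserve $J(kD')kD$, and we obtain a surjection $\operatorname{Der}(kD)^E\to\operatorname{Der}(kD_0)$.

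If $D'\ne1$, its kernel contains $\operatorname{Der}(kD')^E\neq0$, so simplicity forces $D_0=1$. But then $\operatorname{Der}(kD)^E$ preserves $J$ and maps onto $\operatorname{End}_{kE}(V)$, which is not perfect. This contradiction shows that $D'=1$, so $E=1$ and $B$ is nilpotent.

Finally, for nilpotent $B$ we have $HH^1(B)\cong\operatorname{Der}(kD)$. This is simple exactly when $D$ is elementary abelian of order at least $3$, by Jacobson's theorem and [LR, Proposition 2.5]. ∎
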